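\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lyapunov exponents for products of arbitrary invertible random matrices: computation in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P_N=A_N\cdots A_1$, with the $A_i$ drawn independently from a finite list of invertible rational $d\times d$ matrices. It is shown that the largest Lyapunov exponent can be computed to accuracy $\eps$, by a randomized algorithm, in time polynomial in $d$, the length of the input, the reciprocal of the smallest probability, and $1/\eps$. No positivity, irreducibility or contraction is assumed. For fixed $d$ all the exponents are computed deterministically in polynomial time. Replacing $1/\eps$ by $\log(1/\eps)$ makes the problem \#P-hard already for $d=2$. When singular matrices are allowed, the only obstruction to computability is the number of exponents equal to $-\infty$.
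\end{abstract}

\section{Introduction}

The existence of growth rates for products of random matrices was settled in the 1960's by Furstenberg and Kesten \cite{FK60} and by Oseledec \cite{Os68}. Thus let
\begin{equation}\label{PA}
P_N=A_NA_{N-1}\cdots A_1,
\end{equation}
where the $A_i$ are independent copies of a $d\times d$ random matrix $A$ with $\log^+\|A\|$ integrable. With $s_1\ge\cdots\ge s_d$ denoting singular values, the limits
\[
\mu_k=\lim_{N\to\infty}\frac1N\log s_k(P_N)\qquad(k=1,\dots,d)
\]
exist almost surely and are nonrandom. They are the Lyapunov exponents. The existence proofs give no way of finding their values, and in 1973 Kingman \cite{Ki73} put the calculation of such constants first among the open problems of subadditive ergodic theory.

Exact evaluations for general $d$ typically rest on a symmetry. Examples are the results of Newman \cite{Ne86} for real Gaussian matrices, and of Forrester \cite{Fo13} and Kargin \cite{Ka14} for Gaussian matrices multiplied by a fixed matrix. As is emphasized in \cite{Fo13}, in the absence of a formula what is wanted is an efficient method of computation. For a finite list of matrices with positive entries, Pollicott \cite{Po10} gave a method that converges faster than exponentially in the length of the products used; see \cite{JM19} for effective error bounds. Upper and lower bounds obtained by optimization are developed in \cite{PJ13,SFR19}.

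For general matrices the main known result is negative. Tsitsiklis and Blondel \cite{TB97} proved that no algorithm approximates $e^{\mu_1}$ for all pairs of integer matrices. Their examples are singular, and this leaves the classical case of invertible matrices. Here the averages $\frac1N\langle\log\|P_N\|\rangle$ converge to $\mu_1$ from above, and in the irreducible case the theory of Furstenberg and Kifer \cite{FK83} supplies lower bounds which converge too. The continuity theorem of Avila, Eskin and Viana \cite{AEV23} shows that the first convergence is locally uniform in the list. These results come without a rate. Under strong irreducibility and contraction the error is $O(1/N)$ \cite{BL85}, but with a constant that is not controlled by the size of the input. Estimates explicit in $d$ are known for particular large ensembles, such as those of \cite{HJ25,Dr26}.

In this paper Kingman's problem, understood as a question about algorithms, is solved for all finite lists of invertible matrices. By a \emph{list} we mean rational $d\times d$ matrices $M_1,\dots,M_m$, together with the positive rational probabilities with which $A$ takes these values. Write $p$ for the smallest probability and $\ell$ for the total length of the input in bits. Then $d\le\ell$, and for equally likely matrices $1/p=m\le\ell$ as well. Complex entries can be accommodated by doubling $d$. Our main result is the following.

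\begin{prop}\label{P1}
Consider the product (\ref{PA}) for a list of invertible matrices, and let $0<\eps,\eta<1$.

\smallskip\noindent
(a) There is a randomized algorithm which, with probability at least $1-\eta$, returns $\mu_1$ to within $\eps$. Its number of bit operations is bounded by a polynomial in $\ell$, $1/p$, $1/\eps$ and $\log(1/\eta)$, and this polynomial does not depend on $d$.

\smallskip\noindent
(b) For each fixed $d$ there is a deterministic algorithm which returns all of $\mu_1,\dots,\mu_d$ to within $\eps$, in time polynomial in $\ell$, $1/p$ and $1/\eps$.
\end{prop}

The difficulty in (a) is to exclude long transients. With singular matrices, a word which first appears after about $2^d$ steps can alter the growth rate permanently. The next result shows that invertible matrices cannot behave in this way. It is not restricted to finite lists.

\begin{prop}\label{P2}
Let $A$ be an invertible complex $d\times d$ random matrix with $\|A\|\le1$. Let $L\ge1$ and $0<p\le1$ be such that
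\begin{equation}\label{H1}
\big\langle\|A^{-1}\|^{1/L}\big\rangle\le e
\end{equation}
and, for every linear functional $\varphi$ on the $d\times d$ matrices,
\begin{equation}\label{H2}
\Pr\Big(|\varphi(A)|\ge e^{-L}\,{\rm ess\,sup}\,|\varphi(A)|\Big)\ge p .
\end{equation}
Then, with $C$ an absolute constant, for all $N\ge1$
\begin{equation}\label{rate}
0\le\frac1N\big\langle\log\|P_N\|\big\rangle-\mu_1\le C\,L\,d^6p^{-3/2}\,\frac{\log(2Nd/p)}{\sqrt N}.
\end{equation}
\end{prop}

For a finite list, (\ref{H2}) holds trivially with $p$ the smallest probability. The normalization $\|A\|\le1$ is harmless, since dividing $A$ by $\|A\|$ does not change the difference in (\ref{rate}).

In view of \cite{Po10} one might hope for a much better dependence on $\eps$ than that of Proposition \ref{P1}. Under standard complexity assumptions, no algorithm for general lists can achieve this.

\begin{prop}\label{P3}
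Consider lists of equally likely invertible $2\times2$ matrices. Computing $\mu_1$ to within $2^{-b}$, with $b$ given in unary, is \#P-hard. Under the exponential time hypothesis there is a $c>0$ such that no deterministic algorithm achieves accuracy $\eps$ in time $\ell^{O(1)}\eps^{-c}$.
\end{prop}

Finally, the undecidability found in \cite{TB97} can be located precisely. It resides in a single integer between $0$ and $d$.

\begin{prop}\label{P4}
There is a deterministic algorithm which, given an arbitrary list, the number $r$ of its exponents that are finite, and $\eps>0$, returns $\mu_1,\dots,\mu_r$ to within $\eps$. For each fixed list the time is polynomial in $1/\eps$. In particular, every finite Lyapunov exponent of every list is a computable real number.
\end{prop}

Section 2 contains the proof of Proposition \ref{P2}, followed by those of Propositions \ref{P1} and \ref{P3}. Singular matrices are treated in Section 3. In Section 4 we examine the parameters in (\ref{rate}), consider general Gaussian matrices, and state what remains open.

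\section{Proofs}

\subsection{Background theory}

We write $|x|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The letter $C$ denotes absolute constants which may change from line to line. Set
\[
P_{j,i}=A_j\cdots A_{i+1}\quad(0\le i\le j),\qquad P_{i,i}=I .
\]
By subadditivity,
\begin{equation}\label{sub}
\mu_1=\lim_{N\to\infty}\frac1N\langle\log\|P_N\|\rangle=\inf_N\frac1N\langle\log\|P_N\|\rangle ,
\end{equation}
which gives the first inequality in (\ref{rate}). The sum $\mu_1+\cdots+\mu_k$ is the largest exponent of the exterior power $\wedge^kA$ (see e.g.~\cite{BL85}). By Jensen's inequality, (\ref{H1}) gives $\langle\log\|A^{-1}\|\rangle\le L$, and so
\begin{equation}\label{low}
\mu_1\ge-L,\qquad\langle\log|\det A|\rangle\ge-dL .
\end{equation}

Two facts about changes of basis are needed. The first transfers bounds from one basis to another, at a cost that does not depend on how far apart the bases are. Its proof uses a diagonal rescaling in the spirit of Bochi's inequality for the joint spectral radius \cite{Bo03}; see also \cite{Mo16}.

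\begin{lemma}\label{L1}
Let $M,K\ge1$, and let $B_1,\dots,B_n$ be $d\times d$ matrices with $\|B_t\|\le M$. Suppose that for some invertible $g$ one has $\|gB_j\cdots B_{i+1}g^{-1}\|\le K$ for all $0\le i\le j\le n$. Then
\[
\|B_n\cdots B_1\|\le(4nd^2MK)^d .
\]
\end{lemma}

\begin{proof}
We use the following observation twice. Suppose all products of consecutive terms of $T_1,\dots,T_n$ have norm at most $K'\ge1$, and $\|T_t'-T_t\|\le1/(2nK')$. Then all products of consecutive terms of $T'_1,\dots,T'_n$ have norm at most $2K'$. This follows by induction on $j-i$ from
\[
T'_j\cdots T'_{i+1}=T_j\cdots T_{i+1}+\sum_{t=i+1}^jT_j\cdots T_{t+1}(T'_t-T_t)T'_{t-1}\cdots T'_{i+1}.
\]

By the singular value decomposition we may take $g={\rm diag}(g_1,\dots,g_d)$ with $g_1\ge\cdots\ge g_d>0$. Put $G=4nd^2MK$, and define a diagonal matrix $h$ by $h_d=1$ and $h_k/h_{k+1}=\min(g_k/g_{k+1},G)$. Call a position $(a,b)$ \emph{far} if $g_k/g_{k+1}>G$ for some $k$ with $b\le k<a$. At a far position $g_a/g_b\le h_a/h_b\le1/G$. At every other position $h_a/h_b\le g_a/g_b$.

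Let $\hat B_t$ be $B_t$ with its far entries replaced by zero. Then both $g(B_t-\hat B_t)g^{-1}$ and $h(B_t-\hat B_t)h^{-1}$ have norm at most $dM/G=1/(4ndK)$. By the observation, each product $\hat P$ of consecutive $\hat B_t$ satisfies $\|g\hat Pg^{-1}\|\le2K$. The $\hat B_t$ are block upper triangular, so $\hat P$ vanishes at the far positions. Hence the entries of $h\hat Ph^{-1}$ have modulus at most $2K$, and $\|h\hat Ph^{-1}\|\le2dK$. The observation with $K'=2dK$ now gives $\|hB_n\cdots B_1h^{-1}\|\le4dK\le G$. It remains to note that $\|h\|\,\|h^{-1}\|\le G^{d-1}$.
\end{proof}

The second fact is a matrix form of Lewis's change of density \cite{Le78}, which was extended to small exponents in \cite{SZ01}.

\begin{lemma}\label{L2}
Let $0<s<1$ and let $X$ be a bounded random positive definite $d\times d$ matrix. The function
\begin{equation}\label{J}
Q\mapsto(\det Q)^{s/d}\big\langle(\Tr XQ^{-1})^s\big\rangle
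\end{equation}
has a minimizer among positive definite $Q$, unique up to a scalar factor. If $Q=g^\dagger g$ is a minimizer and $\tilde X=(g^\dagger)^{-1}Xg^{-1}$, then
\begin{equation}\label{lew}
\big\langle(\Tr\tilde XH)^s\big\rangle\ge\frac1d\big\langle(\Tr\tilde X)^s\big\rangle\,\Tr(H^s)\qquad\text{for all }H\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The function is continuous and scale invariant. On $\det Q=1$ it is at least a positive constant times $(\Tr Q^{-1})^s$, so a minimizer $g^\dagger g$ exists. Differentiating along $Q=g^\dagger e^{tS}g$, with $S$ Hermitian and traceless, shows that $\langle(\Tr\tilde X)^{s-1}\tilde X\rangle$ is a multiple of $I$. Taking the trace identifies the multiple as $\frac1d\langle(\Tr\tilde X)^s\rangle$. Concavity of $y^s$, applied in an eigenbasis of $H$, gives
\[
(\Tr\tilde XH)^s\ge(\Tr\tilde X)^{s-1}\,\Tr(\tilde XH^s).
\]
Averaging proves (\ref{lew}). If $\det H=1$ and $H\ne I$ then $\Tr(H^s)>d$, so (\ref{lew}) also gives uniqueness.
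\end{proof}

\subsection{Proof of Proposition \ref{P2}: the irreducible case}

Assume the hypotheses of Proposition \ref{P2}. Fix $N$ and put $\Lambda=\log(2Nd/p)$. Call $A$ irreducible if no subspace of $\mathbb C^d$ other than $0$ and $\mathbb C^d$ is invariant under all matrices in its support.

\begin{lemma}\label{L3}
Suppose $A$ is irreducible, $\eps>0$ and $\mu_1+\eps\le\theta\le0$. There is a nonrandom invertible $g$ such that the variables
\[
Z_j=\max_{0\le i\le j}\log\Big(e^{-\theta(j-i)}\|gP_{j,i}g^{-1}\|\Big)
\]
satisfy
\begin{equation}\label{tail}
\Pr(Z_j>kz)\le2^{-k}\quad(1\le j\le N,\ k=1,2,\dots),\qquad z=\frac{Cd^{11}L^2\Lambda}{p^3\eps}.
\end{equation}
\end{lemma}

The idea is as follows. Suppose that every vector has a fair chance of keeping pace with $e^{\theta t}$ for about $N$ steps. A vector which falls behind can then try again, and $\mu_1$ cannot be much less than $\theta$. On the other hand, if $Z_N$ is large then there are many starting times from which \emph{some} vector keeps pace, as in Pliss's lemma \cite{Pl72}. We choose $g$ by a fixed point argument, so that ``some'' implies ``every'' at a polynomial cost in probability.

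By (\ref{low}), $\theta\ge-L$ and $\eps\le L$. Define
\begin{equation}\label{par}
\delta=\frac p{2d^3},\qquad s=\frac\delta L,\qquad\Delta=\frac{3Ld^2}p,\qquad\text{so that}\quad sd\Delta=\frac32 .
\end{equation}
Let $\sigma,\tau$ be geometric variables, independent of each other and of the $A_i$, with
\[
\Pr(\sigma\ge n)=(1-\delta)^n,\qquad\Pr(\tau\ge n)=\Big(\frac N{N+1}\Big)^n\qquad(n=0,1,\dots).
\]
Note that $\langle\tau\rangle=N$. For positive definite $Q$ set
\begin{equation}\label{R}
R_{j,i}(Q)=\Big(\sum_{t=i}^je^{2\theta(t-i)}(P_{t,i}^\dagger QP_{t,i})^{-1}\Big)^{-1},\qquad
X(Q)=P_\sigma^\dagger R_{\sigma+\tau,\sigma}(Q)P_\sigma .
\end{equation}
Inversion reverses the order of positive definite matrices, so
\begin{equation}\label{Rle}
R_{j,i}(Q)\le e^{-2\theta(t-i)}P_{t,i}^\dagger QP_{t,i}\qquad(i\le t\le j).
\end{equation}
In particular $0<X(Q)\le\|Q\|I$.

\medskip
\emph{The first step is the choice of basis.} Let $\mathcal K$ be the set of $Q\ge0$ with $\Tr Q=1$ such that $A^\dagger QA\le e^{2\Delta}Q$ on the support of $A$. This set is compact and convex, and it contains $I/d$. The kernel of any $Q\in\mathcal K$ is an invariant subspace, so by irreducibility $Q$ is positive definite. For $Q\in\mathcal K$ let $\Phi(Q)$ be the minimizer of trace one that Lemma \ref{L2} assigns to $X=X(Q)$.

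We claim that $\Phi(Q)\in\mathcal K$. Write $\Phi(Q)=g^\dagger g$ and $\tilde A=gAg^{-1}$. Conditionally on $\sigma\ge1$, the matrix $X$ has the law of $A^\dagger X'A$, where $X'$ is a copy of $X$ independent of $A$. Therefore, by (\ref{lew}),
\[
\big\langle(\Tr\tilde X)^s\big\rangle\ge(1-\delta)\big\langle(\Tr\tilde X'\tilde A\tilde A^\dagger)^s\big\rangle
\ge\frac{1-\delta}d\big\langle(\Tr\tilde X)^s\big\rangle\Big\langle\sum_{k=1}^ds_k(\tilde A)^{2s}\Big\rangle .
\]
With $y_k=2s\log s_k(\tilde A)$, this gives $\langle\sum_ke^{y_k}\rangle\le d(1+2\delta)$. The determinant does not depend on the basis, so (\ref{low}) gives $\langle\sum_ky_k\rangle\ge-2d\delta$. Hence
\[
\Big\langle\sum_{k=1}^d(e^{y_k}-1-y_k)\Big\rangle\le4d\delta .
\]
Each summand is nonnegative, and $e^y-1-y\ge y^2/2$ for $y\ge0$. Keeping only $k=1$, we obtain
\[
\big\langle(\log^+\|\tilde A\|)^2\big\rangle\le\frac{2d\delta}{s^2}=\frac{4d^4L^2}p .
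\]
Let $e^D$ be the maximum of $\|\tilde A\|$ over the support. Choose unit vectors $u,v$ for which $|u^\dagger\tilde Av|$ attains the value $e^D$ on the support. Applying (\ref{H2}) to this functional gives $\Pr(\log\|\tilde A\|\ge D-L)\ge p$. Thus $D\le L+2d^2L/p\le\Delta$, which proves the claim.

By dominated convergence, the value of (\ref{J}) at $Q'$ for $X=X(Q)$ is jointly continuous in $(Q,Q')\in\mathcal K\times\mathcal K$. Its minimizer $Q'=\Phi(Q)$ is unique, so $\Phi$ is continuous. Brouwer's theorem gives $Q=g^\dagger g$ with $\Phi(Q)=Q$. This is the $g$ of the lemma.

From now on a tilde on $A_t$ or $P_{j,i}$ denotes conjugation by this $g$. Let $\tilde R_{j,i}$ and $\tilde X$ be given by (\ref{R}) with $\tilde P$ in place of $P$ and $I$ in place of $Q$. Then $\tilde X=(g^\dagger)^{-1}X(Q)g^{-1}$, in agreement with the notation of Lemma \ref{L2}. Put
\[
\rho=\big\langle(\Tr\tilde R_{\tau,0})^s\big\rangle .
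\]
The event $\tau=0$ shows that $\rho\ge1/(N+1)$, and the event $\sigma=0$ shows that $\langle(\Tr\tilde X)^s\rangle\ge\delta\rho$. Using $Q\in\mathcal K$, and (\ref{lew}) with $H=xx^\dagger$, we therefore have
\begin{equation}\label{fix}
\|\tilde A\|\le e^\Delta,\qquad\big\langle(x^\dagger\tilde Xx)^s\big\rangle\ge\frac{\delta\rho}d\quad\text{for every unit vector }x .
\end{equation}

\medskip
\emph{The second step is to show that every vector may keep pace.} In the original basis all products have norm at most one. Lemma \ref{L1}, with $M=e^\Delta$ and $K=1$, thus bounds any product $\tilde P$ of $n\ge1$ of the $\tilde A_t$ by $(4nd^2e^\Delta)^d$. Put $\omega=p/d^2\le1$. Since $2sd\le\omega$, we get from (\ref{par})
\begin{equation}\label{prod}
\|\tilde P\|^{2s}\le e^3(4nd^2)^\omega .
\end{equation}
Let $T=16e^3d^3/\delta^3$. As $\langle\sigma^2\rangle\le2/\delta^2$, it follows that
\begin{equation}\label{sig}
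\big\langle\|\tilde P_\sigma\|^{2s}\,\mathbf 1_{\sigma>T}\big\rangle\le\frac{4e^3d^2\langle\sigma^2\rangle}T\le\frac\delta{2d}.
\end{equation}
Moreover $4Td^2\le512e^3\omega^{-7}$, and $\omega^{-\omega}$ is bounded. So (\ref{prod}) gives an absolute constant $C_1\ge1$ such that
\begin{equation}\label{C1}
\|\tilde P\|^{2s}\le C_1\quad\text{for all products of at most $T$ factors.}
\end{equation}

Fix a unit vector $x$. We have $(x^\dagger\tilde Xx)^s\le\|\tilde P_\sigma\|^{2s}(\Tr\tilde R_{\sigma+\tau,\sigma})^s$. The last factor has mean $\rho$ and is independent of $(\sigma,\tilde P_\sigma)$. By (\ref{fix}) and (\ref{sig}),
\[
\big\langle(x^\dagger\tilde Xx)^s\,\mathbf 1_{\sigma\le T}\big\rangle\ge\frac{\delta\rho}{2d}=2C_1\kappa,\qquad\kappa:=\frac{\delta\rho}{4dC_1}.
\]
Since $\tilde R_{j,i}\le I$, the variable being averaged is at most $C_1$. Consequently the event
\begin{equation}\label{ev}
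\sigma\le T,\qquad(x^\dagger\tilde Xx)^s\ge C_1\kappa
\end{equation}
has probability at least $\kappa$.

Recall that $\theta\le0$. For $\sigma\le t\le\sigma+\tau$, (\ref{Rle}) gives $x^\dagger\tilde Xx\le e^{-2\theta t}|\tilde P_tx|^2$. For $t<\sigma\le T$, (\ref{C1}) gives
\[
(x^\dagger\tilde Xx)^s\le|\tilde P_\sigma x|^{2s}\le C_1\big(e^{-\theta t}|\tilde P_tx|\big)^{2s}.
\]
Thus on the event (\ref{ev}) we have $(e^{-\theta t}|\tilde P_tx|)^{2s}\ge\kappa$ for all $t\le\tau$. With
\[
Y_t=\log|\tilde P_tx|-\theta t,\qquad w=\frac1{2s}\log\frac1\kappa,
\]
we have shown that
\begin{equation}\label{surv}
\Pr\big(Y_t\ge-w\text{ for all }t\le\tau\big)\ge\kappa\quad\text{for every unit vector }x .
\end{equation}
Because $\rho\ge1/(N+1)$, we have $w\le C\Lambda/s$.

\medskip
\emph{The third step is to restart after each failure.} Define stopping times $t_0=0$ and $t_{k+1}=\inf\{t>t_k:Y_t<Y_{t_k}-w\}$. Let $F$ be the number of $k\ge1$ with $t_k\le\tau$. The bound (\ref{surv}) is uniform in $x$, and $\tau$ has no memory. Hence $\Pr(F\ge k)\le(1-\kappa)^k$, and $\langle F+1\rangle\le1/\kappa$.

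To control the overshoots put $b_t=\log\|A_t^{-1}\|\ge0$, computed in the original basis. Since $s_d(\tilde A_t)\ge|\det A_t|e^{-(d-1)\Delta}$, we have $Y_t-Y_{t-1}\ge-d(\Delta+b_t)$. Therefore
\begin{align*}
Y_\tau&\ge-(F+1)w-\sum_{k=1}^Fd(\Delta+b_{t_k})\\
&\ge-(F+1)(w+d\Delta+dL\log N)-d\sum_{t=1}^\tau(b_t-L\log N)_+ .
\end{align*}
The inequality $y_+\le e^{y-1}$ and (\ref{H1}) give $\langle(b_t-L\log N)_+\rangle\le L/N$, so the last sum has mean at most $L$. Using $dL\le d\Delta=3/(2s)$, we conclude that
\[
\langle Y_\tau\rangle\ge-\frac{C\Lambda}{s\kappa}\quad\text{for every unit vector }x .
\]

Apply this bound successively over $n$ time intervals whose lengths are independent copies of $\tau$. If $S_n$ is their total length, then $\langle S_n\rangle=nN$ and
\[
\big\langle\log\|\tilde P_{S_n}\|\big\rangle\ge n\Big(\theta N-\frac{C\Lambda}{s\kappa}\Big).
\]
By (\ref{sub}) the left side is $nN\mu_1+o(n)$ as $n\to\infty$. Hence $N\eps\le C\Lambda/(s\kappa)$, which by the definition of $\kappa$ says
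\begin{equation}\label{rho}
N\rho\le\frac{Cd\Lambda}{s\delta\eps}.
\end{equation}

\medskip
\emph{The fourth step is to bound $Z_N$ in terms of $\rho$.} Put $B_t=e^{-\theta}\tilde A_t$ and $B_{j,i}=B_j\cdots B_{i+1}$. Then $\|B_t\|\le e^{2\Delta}$, and so $\|B_t\|^{2s}\le e^6$. From (\ref{R}),
\[
\tilde R_{N,j-1}^{-1}=I+(B_j^\dagger\tilde R_{N,j}B_j)^{-1},\qquad\tilde R_{N,N}=I .
\]
This is the Riccati recursion of Kalman filtering (cf.~\cite{Bo93}). It gives
\[
\det(I+B_j^\dagger\tilde R_{N,j}B_j)=|\det B_j|^2\,\frac{\det\tilde R_{N,j}}{\det\tilde R_{N,j-1}},
\]
and the product over $j$ telescopes:
\begin{equation}\label{tel}
\prod_{j=1}^N\det(I+B_j^\dagger\tilde R_{N,j}B_j)=\det\big(B_{N,0}\tilde R_{N,0}^{-1}B_{N,0}^\dagger\big)=\det\sum_{i=0}^NB_{N,i}B_{N,i}^\dagger .
\end{equation}
The last matrix is at least $I$, and it has an eigenvalue at least $e^{2Z_N}$. Taking logarithms in (\ref{tel}) and using $\log(1+y)\le y^s/s$ shows
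\[
2Z_N\le\frac{e^6d}s\sum_{j=1}^N(\Tr\tilde R_{N,j})^s .
\]
Now $\tilde R_{N,j}$ has the law of $\tilde R_{N-j,0}$, and $\Pr(\tau=n)\ge1/(2eN)$ for $0\le n\le N$. Together with (\ref{rho}) and (\ref{par}) this gives
\[
\langle Z_N\rangle\le\frac{Cd}sN\rho\le\frac{z_0}2,\qquad z_0=\frac{Cd^{11}L^2\Lambda}{p^3\eps}.
\]
The $Z_j$ are nonnegative and stochastically increasing in $j$, so $\Pr(Z_j>z_0)\le1/2$ for $j\le N$.

Finally, read the factors $B_j,B_{j-1},\dots,B_1$ in this order, and close a piece as soon as the product of its factors has norm greater than $e^{z_0}$. A closed piece has norm at most $e^{z_0+2\Delta}$. Given the earlier pieces, a further one is closed with probability at most $1/2$. By submultiplicativity, $Z_j>k(z_0+2\Delta)$ requires at least $k$ closed pieces. Since $\eps\le L$ we have $\Delta\le Cz_0$, and (\ref{tail}) follows. This proves Lemma \ref{L3}.

\subsection{Proof of Proposition \ref{P2}: the general case}

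Let $\eps=Ld^6p^{-3/2}\Lambda/\sqrt N$ and $\theta=\mu_1+\eps$. If $\theta>0$ then (\ref{rate}) is immediate from $\|P_N\|\le1$. So assume $\theta\le0$, in which case $\eps\le L$.

Choose an orthonormal basis adapted to a maximal chain of invariant subspaces. Then $A$ is block upper triangular with irreducible diagonal blocks $A^{(\nu)}$. Each block has norm at most one, satisfies (\ref{H1}) and (\ref{H2}) with the same $L$ and $p$, and has largest exponent at most $\mu_1$. Lemma \ref{L3} therefore gives matrices $g_\nu$ and variables $Z_j^{(\nu)}$ obeying (\ref{tail}). As $z$ increases with the dimension, its value for dimension $d$ serves for all blocks. Let $Z$ be the maximum of $Z_j^{(\nu)}$ over all $\nu$ and all $j\le N$. Then $\Pr(Z>kz)\le dN2^{-k}$, and so
\[
\langle Z\rangle\le C\Lambda z .
\]

Conjugate by the block diagonal matrix with blocks $\zeta^{-\nu}g_\nu$. As $\zeta\to0$, the off-diagonal blocks of each $P_{j,i}$ tend to zero. Thus, for each realization, Lemma \ref{L1} applies to the matrices $e^{-\theta}A_t$ with $M=e^L$ and $K=2e^Z$. It gives
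\[
\log\|P_N\|\le\theta N+d\big(Z+L+\log(8Nd^2)\big).
\]
Averaging, we obtain
\[
\langle\log\|P_N\|\rangle-N\mu_1\le N\eps+\frac{Cd^{12}L^2\Lambda^2}{p^3\eps}=(1+C)N\eps ,
\]
which is (\ref{rate}).

\subsection{Proof of Proposition \ref{P1}}

By Cramer's rule, $\log\|M_i\|$ and $\log\|M_i^{-1}\|$ are at most $\ell^{O(1)}$. So Proposition \ref{P2} applies to $A/\|A\|$ with $L=\ell^{O(1)}$. Also $\|P\|\le\|P\|_2\le\sqrt d\,\|P\|$. Hence there is an explicit $N$, polynomial in $\ell$, $1/p$ and $1/\eps$, for which
\begin{equation}\label{bias}
\Big|\frac1N\langle\log\|P_N\|_2\rangle-\mu_1\Big|\le\frac\eps3,\qquad\frac1N\le\frac\eps3 .
\end{equation}

For (a), draw independent copies of $P_N$ and multiply them out in exact rational arithmetic. The numbers involved have $N\ell^{O(1)}$ bits. Evaluate $\frac1N\log\|P_N\|_2$ to within $\eps/3$ for each copy, and return the sample mean. This variable has modulus at most $\ell^{O(1)}$. By Hoeffding's inequality, $\ell^{O(1)}\eps^{-2}\log(2/\eta)$ copies make the sampling error at most $\eps/3$ with probability at least $1-\eta$.

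For (b), the average in (\ref{bias}) has $m^N$ terms and must be evaluated without sampling. We compress the distribution after each factor, as is done in one dimension when counting knapsack solutions \cite{GKM11}. The compression is the standard construction of an $\alpha$-approximation for half-spaces (see e.g.~\cite{Ch00}).

\begin{lemma}\label{L4}
Given a list of invertible matrices and $N$, the average $\langle\log\|P_N\|_2\rangle$ can be computed deterministically to within $1$, in a time which for fixed $d$ is polynomial in $\ell$ and $N$.
\end{lemma}

\begin{proof}
For probability measures on the real symmetric $d\times d$ matrices, let $\mathcal D(\nu,\nu')$ be the supremum of $|\nu(H)-\nu'(H)|$ over closed half-spaces $H$. Let $\mathcal T\nu$ be the law of $ASA^T$, where $S$ has law $\nu$ and is independent of $A$. For each value of $A$ the map $S\mapsto ASA^T$ is linear and invertible. Therefore
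\begin{equation}\label{con}
\mathcal D(\mathcal T\nu,\mathcal T\nu')\le\mathcal D(\nu,\nu').
\end{equation}
Fix a rational $\alpha\in(0,1)$, and let $\nu_0$ be the point mass at $I$. We construct $\nu_{t+1}$ as the empirical measure of $n$ atoms of $\mathcal T\nu_t$, in such a way that $\mathcal D(\nu_{t+1},\mathcal T\nu_t)\le\alpha$.

The measure $\nu=\mathcal T\nu_t$ has at most $mn$ atoms. By the Sauer--Shelah bound, half-spaces cut out $J\le(mn+1)^{d^2+1}$ subsets $H_1,\dots,H_J$ of them. These can be listed by adding one atom at a time and testing each candidate subset by linear programming. Put $f_j=\mathbf 1_{H_j}-\nu(H_j)$. Choose atoms $S_1,\dots,S_n$ in turn, with $S_k$ minimizing
\[
\sum_{j=1}^J\sum_\pm\prod_{i=1}^k\Big(1\pm\frac\alpha2f_j(S_i)\Big).
\]
Averaging over $S_k$ with law $\nu$ returns the value at the previous step, so the minimum never exceeds $2J$. Since $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, it follows that
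\[
\Big|\frac1n\sum_{i=1}^nf_j(S_i)\Big|\le\frac{2\log(2J)}{\alpha n}+\frac\alpha2 .
\]
This is at most $\alpha$ for a suitable $n$, polynomial in $m$, $d$ and $1/\alpha$.

By (\ref{con}), $\nu_N$ is within $N\alpha$ of the law of $P_NP_N^T$. Every atom of either measure is $PP^T$ for an actual product $P$ of $N$ matrices from the list. So the atoms have $N\ell^{O(1)}$ bits, and on them $\frac12\log\Tr S$ ranges over an interval of length $b=N\ell^{O(1)}$. The superlevel sets of this function are half-spaces. Its two averages thus differ by at most $bN\alpha$, and it suffices to take $\alpha\le1/(2bN)$.
\end{proof}

Lemma \ref{L4} and (\ref{bias}) give $\mu_1$. The same procedure applied to $\wedge^kA$, with accuracy $\eps/2$, gives $\mu_1+\cdots+\mu_k$. Taking differences proves (b).

\subsection{Proof of Proposition \ref{P3}}

Given positive integers $c_0,c_1,\dots,c_n$, let $\mathcal N$ be the number of subsets of $\{1,\dots,n\}$ over which the $c_i$ sum to $c_0$. Computing $\mathcal N$ is \#P-hard. Under the exponential time hypothesis there is a $c'>0$ such that deciding $\mathcal N>0$ is impossible in time $2^{c'n}$ times a polynomial in the input length. This follows from the sparsification lemma \cite{IPZ01} and the usual reduction from 3-SAT, which uses linearly many integers.

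Put $\beta=1+n\sum_{i=0}^nc_i$, and define
\[
v_{i,a}=\beta^{n+1}+\beta^i+ac_i\quad(1\le i\le n,\ a=0,1),\qquad K=n\beta^{n+1}+\sum_{i=1}^n\beta^i+c_0 .
\]
A word in the $2n$ letters $v_{i,a}$ with sum $K$ has at most $n$ letters, so no carries occur in base $\beta$. Comparing digits shows that there are exactly $n!\,\mathcal N$ such words, all of length $n$.

For $0<\alpha\le1/8$ consider the $m=2n+1$ equally likely invertible matrices
\[
U_{i,a}=\begin{bmatrix}1&v_{i,a}\\0&1\end{bmatrix},\qquad V=\begin{bmatrix}\alpha-K&\alpha^3\\1&0\end{bmatrix},
\]
and denote their largest exponent by $\mu_1(\alpha)$. Write vectors as $y\,[\xi\ \ 1]^T$. Then $U_{i,a}$ adds $v_{i,a}$ to $\xi$ and leaves $y$ unchanged, while $V$ acts by
\[
y\mapsto y\xi,\qquad\xi\mapsto\alpha-K+\alpha^3/\xi .
\]
The set of $\xi$ within $2\alpha^2$ of $\mathbb Z+\alpha$ is invariant, since on it $|\xi|\ge\alpha/2$.

Start from $\xi=\alpha$ or $\xi=1+\alpha$; these two vectors form a basis. At each application of $V$ after the first, the incoming $\xi$ is within $2\alpha^2$ of $S-K+\alpha$, where $S$ is the sum of the letters since the previous $V$. So $\log|y|$ increases by $\log|S-K+\alpha|+O(\alpha)$, with an absolute implied constant. Just after each $V$ the value of $\xi$ is bounded. The successive sums $S$ are independent and identically distributed, with $\Pr(S=K)=n!\,\mathcal N/m^{n+1}$. The law of large numbers then gives
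\begin{align*}
m\,\mu_1(\alpha)&=\big\langle\log|S-K+\alpha|\big\rangle+O(\alpha)\\
&=\Pr(S=K)\log\alpha+\big\langle\mathbf 1_{S\ne K}\log|S-K|\big\rangle+O(\alpha).
\end{align*}
Consequently
\[
\mu_1(\alpha)-\mu_1(\alpha/2)=\frac{n!\,\log2}{m^{n+2}}\,\mathcal N+O(\alpha).
\]
The coefficient of $\mathcal N$ is at least $2^{-Cn}$. Thus two exponents, computed with $\alpha=\eps=2^{-C'n}$ for a sufficiently large absolute integer $C'$, determine $\mathcal N$. The lists have polynomial length, and both assertions follow.

\section{Lyapunov exponents for singular matrices}

We now prove Proposition \ref{P4}. The product is cut at the occurrences of a word of least rank. In the case of rank one this renewal device is classical (see e.g.~\cite{Pi85}). For higher rank it leaves a product of invertible matrices with infinitely many possible values, and this is the reason for the generality of Proposition \ref{P2}.

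Clearing denominators shifts all the exponents by a known constant, so assume the $M_i$ have integer entries. Let $r_0$ be the least rank of a product of them. For $k\le r_0$ the matrix $\wedge^kP_N$ is integral and nonzero, so has norm at least one. For $k>r_0$ it is almost surely zero for large $N$. Hence $r_0$ is the given number $r$ of finite exponents. Assume $r\ge1$.

Since $r$ is known, a search through the words finds one whose product $M$ has rank $r$. Grouping the factors into blocks of the length of this word multiplies the exponents by that length. We may therefore suppose that $M$ is a member of the list, chosen with probability $q$. All constants below can be computed from these data.

Factor $M=UV$ with $U,V$ rational, of sizes $d\times r$ and $r\times d$. Let $T_0<T_1<\cdots$ be the times at which $M$ is chosen, and put
\[
W_j=V\,P_{T_j-1,\,T_{j-1}}\,U\qquad(j\ge1).
\]
These $r\times r$ matrices are independent and identically distributed. They are invertible, because $UW_jV$ is a product from the list and so has rank at least $r$. Moreover
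\[
P_{T_n}=U\,W_n\cdots W_1\,(VP_{T_0-1}),
\]
where the outer factors have rank $r$ and do not depend on $n$. Since $T_n/n\to1/q$, the exponents $\mu_1,\dots,\mu_r$ are $q$ times those of the $W_j$. It thus suffices to compute the largest exponent of $E_j=\wedge^kW_j$ for each $k\le r$.

We check the hypotheses of Proposition \ref{P2} for $\hat E=E_1/\|E_1\|$. The entries of the $W_j$ have a fixed common denominator, so $|\det W_j|$ is bounded below. Consequently
\begin{equation}\label{gap}
\log\|E_j^{\pm1}\|\le c_1(T_j-T_{j-1}).
\end{equation}
The gaps $T_j-T_{j-1}$ are geometric, so (\ref{H1}) holds for all $L$ beyond a computable value.

Next consider the span of the matrices $\wedge^kP$, where $P$ is a product of at most $n$ members of the list other than $M$. It grows strictly with $n$ until it stabilizes, which happens by $n=\binom dk^2$. So we can find values $\hat E^{(1)},\dots,\hat E^{(u)}$ of $\hat E$ which form a basis for the span of all its values. For a computable $L$, every matrix of norm at most one in this span has coordinates whose moduli sum to at most $e^L$. Then
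\[
\max_i|\varphi(\hat E^{(i)})|\ge e^{-L}\,{\rm ess\,sup}\,|\varphi(\hat E)|
\]
for every $\varphi$. So (\ref{H2}) holds, with $p$ the least probability of the words giving the $\hat E^{(i)}$.

By Proposition \ref{P2} it remains to compute $\langle\log\|E_N\cdots E_1\|_2\rangle$ to within $O(1)$, for $N=\lceil c_2\eps^{-3}\rceil$. Condition on all $N$ gaps being at most $c_3\log(2N)$, where $c_3$ is chosen so that this fails with probability at most $(2N)^{-2}$. By (\ref{gap}) the logarithm has second moment $O(N^2)$. The Cauchy--Schwarz inequality then shows that the conditioning changes its mean by $O(1)$. After conditioning, the $E_j$ are drawn independently from a list of invertible rational matrices of total length $N^{O(1)}$. Lemma \ref{L4} completes the proof.

The number $r$ cannot be omitted from the input, even if $\mu_1$ is known to be finite. Take a list of integer matrices, and form the direct sum of each with the scalar $1/2$. Then $\mu_1=-\log2$ if some product of the original matrices is zero, and $\mu_1\ge0$ otherwise. Which case holds is undecidable \cite{Pa70}. This is the mechanism of \cite{TB97}.

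\section{Discussion}

Each of $N$, $p$ and $d$ must enter (\ref{rate}) at least polynomially. For $N$, let $A$ be ${\rm diag}(1,e^{-1})$ or ${\rm diag}(e^{-1},1)$ with equal probability. Then $\log\|P_N\|-N\mu_1$ is half the modulus of a simple random walk, so the order $N^{-1/2}$ is optimal up to the logarithm.

For $p$, take the example of Kifer \cite{Ki82}. Here $A$ is ${\rm diag}(1,e^{-1})$ with probability $1-p$, and interchanges the coordinates with probability $p$. Then $\mu_1=-(1-p)/2$, whereas $\frac1N\langle\log\|P_N\|\rangle\ge-pN$. So $N$ must be at least of order $1/p$.

For $d$, let $A$ be a fixed cyclic shift with $d/2$ consecutive weights equal to $1$ and the others equal to $e^{-1}$. Then $\mu_1=-1/2$, but $\|P_N\|=1$ for $N\le d/2$. We have not tried to optimize the powers of $d$ and $p$ in (\ref{rate}), and the value of $N$ it prescribes is far too large for practical use.

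For the isotropic Gaussian matrices of \cite{Ne86,Fo13}, the Monte Carlo estimate of $\mu_1$ obtained by following one vector has no bias. Proposition \ref{P2} bounds the bias of the estimate based on $\|P_N\|$ when isotropy is dropped altogether. A real or complex Gaussian matrix with arbitrary mean and covariance can be written $A=\sum_{j=0}^n\xi_jG_j$. Here the $G_j$ are fixed, $\xi_0=1$, the other $\xi_j$ are independent standard real normals, and $n\le2d^2$. Divide $A$ by $|\xi|(\sum_j\|G_j\|^2)^{1/2}$, which makes its norm at most one. The Paley--Zygmund and Markov inequalities give
\[
\Pr\Big(|\varphi(A)|^2\ge\frac12\sum_j|\varphi(G_j)|^2\Big)\ge\frac1{12},\qquad
\Pr\big(|\xi|^2>72d^2\big)\le\frac1{24}.
\]
So the normalized matrix satisfies (\ref{H2}) with $p=1/24$ for any $L\ge\log(12d)$, whatever the covariance. Only the invertibility condition (\ref{H1}) remains to be checked.

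One question is left open. Applying Proposition \ref{P1}(a) to $\wedge^kA$ computes $\mu_1+\cdots+\mu_k$ at an additional cost polynomial in $\binom dk$. Any fixed number of exponents at either end of the spectrum is thus obtained in polynomial time, and the whole spectrum with an additional factor $2^{O(d)}$. We have not been able to decide whether an exponent in the middle of the spectrum, such as $\mu_{\lfloor d/2\rfloor}$, can be computed in time polynomial in $d$.

\begin{thebibliography}{99}

\bibitem{AEV23} A.~Avila, A.~Eskin and M.~Viana, \emph{Continuity of the Lyapunov exponents of random matrix products}, arXiv:2305.06009.

\bibitem{Bo03} J.~Bochi, \emph{Inequalities for numerical invariants of sets of matrices}, Linear Algebra Appl. \textbf{368} (2003), 71--81.

\bibitem{Bo93} P.~Bougerol, \emph{Kalman filtering with random coefficients and contractions}, SIAM J. Control Optim. \textbf{31} (1993), 942--959.

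\bibitem{BL85} P.~Bougerol and J.~Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem{Ch00} B.~Chazelle, \emph{The discrepancy method}, Cambridge University Press, 2000.

\bibitem{Dr26} R.~Drogin, \emph{Quantitative Furstenberg theory for large random matrices}, arXiv:2608.22543.

\bibitem{Fo13} P.J.~Forrester, \emph{Lyapunov exponents for products of complex Gaussian random matrices}, J. Stat. Phys. \textbf{151} (2013), 796--808.

\bibitem{FK60} H.~Furstenberg and H.~Kesten, \emph{Products of random matrices}, Ann. Math. Statist. \textbf{31} (1960), 457--469.

\bibitem{FK83} H.~Furstenberg and Y.~Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. \textbf{46} (1983), 12--32.

\bibitem{GKM11} P.~Gopalan, A.~Klivans, R.~Meka, D.~\v Stefankovi\v c, S.~Vempala and E.~Vigoda, \emph{An FPTAS for \#Knapsack and related counting problems}, Proc. 52nd IEEE FOCS (2011), 817--826.

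\bibitem{HJ25} B.~Hanin and T.~Jiang, \emph{Global universality of singular values in products of many large random matrices}, arXiv:2503.07872.

\bibitem{IPZ01} R.~Impagliazzo, R.~Paturi and F.~Zane, \emph{Which problems have strongly exponential complexity?}, J. Comput. System Sci. \textbf{63} (2001), 512--530.

\bibitem{JM19} N.~Jurga and I.~Morris, \emph{Effective estimates on the top Lyapunov exponents for random matrix products}, Nonlinearity \textbf{32} (2019), 4117--4146.

\bibitem{Ka14} V.~Kargin, \emph{On the largest Lyapunov exponent for products of Gaussian matrices}, J. Stat. Phys. \textbf{157} (2014), 70--83.

\bibitem{Ki82} Y.~Kifer, \emph{Perturbations of random matrix products}, Z. Wahrsch. Verw. Gebiete \textbf{61} (1982), 83--95.

\bibitem{Ki73} J.F.C.~Kingman, \emph{Subadditive ergodic theory}, Ann. Probab. \textbf{1} (1973), 883--909.

\bibitem{Le78} D.R.~Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. \textbf{63} (1978), 207--212.

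\bibitem{Mo16} I.D.~Morris, \emph{An inequality for the matrix pressure function and applications}, Adv. Math. \textbf{302} (2016), 280--308.

\bibitem{Ne86} C.M.~Newman, \emph{The distribution of Lyapunov exponents: exact results for random matrices}, Commun. Math. Phys. \textbf{103} (1986), 121--126.

\bibitem{Os68} V.I.~Oseledec, \emph{A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems}, Trans. Moscow Math. Soc. \textbf{19} (1968), 197--231.

\bibitem{Pa70} M.S.~Paterson, \emph{Unsolvability in $3\times3$ matrices}, Stud. Appl. Math. \textbf{49} (1970), 105--107.

\bibitem{Pi85} S.~Pincus, \emph{Strong laws of large numbers for products of random matrices}, Trans. Amer. Math. Soc. \textbf{287} (1985), 65--89.

\bibitem{Pl72} V.A.~Pliss, \emph{On a conjecture due to Smale}, Differ. Uravn. \textbf{8} (1972), 268--282.

\bibitem{Po10} M.~Pollicott, \emph{Maximal Lyapunov exponents for random matrix products}, Invent. Math. \textbf{181} (2010), 209--226.

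\bibitem{PJ13} V.Yu.~Protasov and R.M.~Jungers, \emph{Lower and upper bounds for the largest Lyapunov exponent of matrices}, Linear Algebra Appl. \textbf{438} (2013), 4448--4468.

\bibitem{SZ01} G.~Schechtman and A.~Zvavitch, \emph{Embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$}, Math. Nachr. \textbf{227} (2001), 133--142.

\bibitem{SFR19} D.~Sutter, O.~Fawzi and R.~Renner, \emph{Bounds on Lyapunov exponents via entropy accumulation}, arXiv:1905.03270.

\bibitem{TB97} J.N.~Tsitsiklis and V.D.~Blondel, \emph{The Lyapunov exponent and joint spectral radius of pairs of matrices are hard---when not impossible---to compute and to approximate}, Math. Control Signals Systems \textbf{10} (1997), 31--40.

\end{thebibliography}

\end{document}
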